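\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{define}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\n}[1]{\lVert #1\rVert}
\newcommand{\bu}{\mathbf u}
\newcommand{\st}{\mathfrak t}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\Uin}{U^{\mathrm{in}}}
\newcommand{\bin}{b^{\mathrm{in}}}

\begin{document}
\title[The range of non-uniqueness in law for 3D MHD]{The exact range of non-uniqueness in law for the three-dimensional magnetohydrodynamics system forced by random noise}
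\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the three-dimensional magnetohydrodynamics system with viscosity $(-\Delta)^{m_1}$, resistivity $(-\Delta)^{m_2}$, and additive or linear multiplicative noise. We prove that uniqueness in law holds for solutions of bounded energy if and only if $m_1\ge\frac54$ and $m_1+m_2\ge\frac52$, with a mild regularity condition on the boundary of this region. One part of the complementary range is treated by convex integration from arbitrary data. In the rest we construct a continuum of Leray--Hopf solutions from one datum, without a deterministic force. The results also hold for zero noise.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Motivation from physics and mathematics}
Magnetohydrodynamics (MHD) describes a conducting fluid and the magnetic field that it carries. Random forces model stirring, and fractional Laplacians let viscosity and resistivity act with different strengths at small scales. Let $\T^3\triangleq[-\pi,\pi]^3$, $\Lambda\triangleq(-\Delta)^{1/2}$ and $m_1,m_2>0$. The velocity $u$ and the magnetic field $b$ are mean-zero, divergence-free, and solve
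\begin{equation}\label{mhd}
\begin{aligned}
&du+[\Lambda^{2m_1}u+\PP\dv(u\otimes u-b\otimes b)]dt=F_1(u)dB_1,\\
&db+[\Lambda^{2m_2}b-\curl(u\times b)]dt=F_2(b)dB_2,
\end{aligned}
\end{equation}
where $\PP$ is the Leray projection and $B_1,B_2$ are independent. In the \emph{additive} case, $F_k\equiv1$ and $B_k$ is a Wiener process with trace-class covariance $G_kG_k^*$, possibly zero. In the \emph{linear multiplicative} case, $F_k(x)=x$ and $B_k$ is a real Wiener process.

A unit of kinetic energy concentrated at scale $r$ shears itself at the rate $r^{-5/2}$, and viscosity acts at the rate $r^{-2m_1}$. A unit of magnetic energy drives a viscous flow that shears it at the rate $r^{2m_1-5}$, and resistivity acts at the rate $r^{-2m_2}$. Diffusion keeps up with both effects exactly when
\begin{equation}\label{crit}
m_1\ge\tfrac54\quad\text{and}\quad m_1+m_2\ge\tfrac52 .
\end{equation}
We show that \eqref{crit} is the dividing line for uniqueness in law.

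\subsection{Previous works}
Write $U=(u,b)$. Let $L^2_\sigma$ be the space of mean-zero divergence-free fields in $L^2$, and put $H\triangleq L^2_\sigma\times L^2_\sigma$ and $V\triangleq H\cap(\dot H^{m_1}\times\dot H^{m_2})$.

\begin{define}
A \emph{martingale solution} from $\Uin\in H$ is an adapted, weakly continuous, $H$-valued process, on some filtered space carrying $(B_1,B_2)$, which solves \eqref{mhd} in distributions and satisfies
$\mathbb E[\sup_{t\le T}\n U_H^k+\int_0^T\n U_{H^\gamma}^2dt]<\infty$ for some $\gamma>0$ and all $k,T$.

It is a \emph{Leray--Hopf solution} if, for all $t$,
\begin{equation}\label{energy}
\mathbb E\Big[e^{-\iota t}\n{U(t)}_H^2+2\int_0^te^{-\iota s}\n U_V^2ds\Big]\le\n\Uin_H^2+t\sum_k\operatorname{Tr}(G_kG_k^*).
\end{equation}
Here $\iota=0$ in the additive case, while $\iota=1$ and $G_k=0$ in the multiplicative case.

It is \emph{admissible} if almost surely every $[0,T]$ is a finite union of intervals, on each of which $U\in L^2_tV$ or $U\in L^\infty_tH^\gamma$ for some $\gamma>0$.

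A distributional solution adapted to the filtration of the noise is called \emph{probabilistically strong}.
\end{define}

Admissibility covers Leray--Hopf solutions, convex integration solutions in $C_tH^\gamma$, and their concatenations.

Wu \cite{W11} proved global regularity for smooth data under \eqref{crit} without noise. For $L^2$ data see \cite{KK23}, which treats a model without inertia, and the remarks in \cite{KLN24}. Convex integration for the Navier--Stokes equations is due to Buckmaster and Vicol \cite{BV19}. It was carried up to the exponent $\frac54$ in \cite{BCV22,LT20} and adapted to noise by Hofmanov\'a, Zhu and Zhu \cite{HZZ19}. Building on \cite{BBV20} and on work of Chen and Liu, Yamazaki \cite{Y21} proved non-uniqueness in law for \eqref{mhd} when $m_1,m_2<1$, and asked whether $1$ can be replaced by $\frac54$.

Stronger diffusion has since been reached by temporal intermittency, which gives up the bound on the energy. Deterministic results of this type are due to Li, Zeng and Zhang \cite{LZZ21,LZZ22}. For additive noise, Cao, Li and Zhang \cite{CLZ24} treated $m_1=m_2\in[1,\frac32)$ in $L^2_{t,x}$, and Yamazaki \cite{Y24} treated $m_1,m_2\in[1,\frac54)$ in $C_tL^p\cap L^2_tH^\gamma$ with $p<\frac43$. In $C_tL^2$, Miao and Ye \cite{MY22} reached the deterministic case $m_1=m_2=1$. See also Dai's inverse cascade \cite{D26}.

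In the Leray--Hopf class, the approach through self-similar instability \cite{JS15,V18} led to non-uniqueness for forced Navier--Stokes equations \cite{ABC22}. There are forced versions with noise \cite{BJLZ23,HZZ23,CDZ25} and for MHD \cite{XZ24}. For the unforced deterministic Navier--Stokes equations with $m_1=1$ see \cite{HWY25,HQSZ26}. We know of no earlier non-uniqueness result for \eqref{mhd} with bounded energy and $m_1\ge\frac54$, and of none for Leray--Hopf solutions of \eqref{mhd} with additive noise and no further force.

\section{Statement of main results}
In the additive case we sometimes assume
\begin{equation}\tag{N$_s$}
\operatorname{Tr}(\Lambda^{2\max\{s-m_k,0\}}G_kG_k^*)<\infty,\qquad k=1,2.
\end{equation}
The hypothesis of \cite{Y21} is (N$_s$) for some $s>\frac52$. In the multiplicative case (N$_s$) is void. Every theorem below covers both types of noise.

\begin{theorem}\label{T1}
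Let $m_1,m_2>0$ and assume {\rm(N$_s$)} for some $s>\frac72$. Uniqueness in law holds among admissible martingale solutions of \eqref{mhd}, for every datum in $H$, if and only if \eqref{crit} holds. If \eqref{crit} fails, there is a deterministic datum from which such solutions have infinitely many laws on $[0,T]$, for every $T>0$.
\end{theorem}

This follows from three more precise results. Let $m_2^*\triangleq\min\{\max\{m_2,\frac34\},\frac54\}$.

\begin{theorem}\label{T2}
Suppose that
\begin{equation}\label{regA}
m_1<1+\frac1{14-8m_2^*}.
\end{equation}
Let $\Uin\in H\cap H^{s_0}$ for some $s_0>0$, let $T,K>0$, and let $\varkappa\in(0,1)$. There exist $\gamma>0$, a stopping time $\st>0$ with $\mathbf P(\st\ge T)>\varkappa$, and a probabilistically strong solution $U\in C([0,\infty);H)$ from $\Uin$ with
$\operatorname{ess\,sup}_\Omega\n U_{C([0,\st];H^\gamma)}<\infty$.
On $\{\st\ge T\}$ it satisfies $\n{u(T)}_{L^2}>K$, and also $\n{b(T)}_{L^2}>K$ if $m_2<\frac54$.

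Moreover, for every datum in $H$ and every $T>0$, admissible martingale solutions have infinitely many laws on $[0,T]$.
\end{theorem}

\begin{theorem}\label{T3}
Suppose that $m_1>\max\{1,m_2\}$, that $m_1+m_2<\frac52$, and that {\rm(N$_s$)} holds for some $s>\frac52$. There exist $\bin\in L^2_\sigma$, smooth away from the origin, and $\gamma,\mathfrak a>0$ with the following property. For every $c\in[0,1]$ there is a Leray--Hopf solution from $(0,\bin)$ such that
\begin{equation}\label{germ}
\limsup_{t\to0}t^{1-\gamma}\n{\nabla u(t)}_{L^\infty}=c\,\mathfrak a\quad\text{almost surely.}
\end{equation}
The laws of these solutions are mutually singular on every $[0,T]$. For zero noise the solutions are deterministic.
\end{theorem}

\begin{theorem}\label{T4}
Suppose that \eqref{crit} holds, and {\rm(N$_s$)} for some $s>\frac72$. Then pathwise uniqueness and uniqueness in law hold among admissible martingale solutions, for every datum in $H$. If both inequalities in \eqref{crit} are strict, they hold among all martingale solutions.
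\end{theorem}

\begin{proof}[Proof of Theorem \ref{T1}]
Suppose that \eqref{crit} fails. If $m_1>\max\{1,m_2\}$, then $m_1+m_2<\frac52$ and Theorem \ref{T3} applies. Otherwise $m_1\le1$, or $m_1\le m_2$ and $m_1<\frac54$. In both cases \eqref{regA} holds, because
\begin{equation}\label{diag}
1-(m-1)(14-8m)=(5-4m)(3-2m)>0\qquad\text{for }m<\tfrac54 .
\end{equation}
So Theorem \ref{T2} applies. The converse is Theorem \ref{T4}.
\end{proof}

\begin{remark}
Theorem \ref{T2} contains the theorems of \cite{Y21}, for prescribed data and trace-class noise. Its building blocks are moving boxes, which are related to the box flows of \cite{MY22}. Miao and Ye also use heat flows as correctors. Our boxes move obliquely, in the spirit of the sweeping trajectories of \cite{BCK24}.

For $m_1>\frac54$ the velocity is too regular for such a scheme, and Theorem \ref{T3} has a different mechanism. The datum oscillates faster and faster near a point, so resistivity erases it from the inside out. Its averaged Maxwell stress is a self-similar equilibrium, which contains a compressed sheet. The sheet buckles. We tune the amplitude so that the instability grows more slowly than the averaging errors and the noise decay. The use of an unstable self-similar mode comes from \cite{JS15,V18,ABC22}. Decaying oscillations in the datum are also used to produce a stress by Coiculescu and Palasek \cite{CP25}.
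\end{remark}

\begin{remark}
Theorems \ref{T3} and \ref{T4} settle uniqueness of Leray--Hopf solutions whenever $m_1\ge\frac54$ or $m_1>\max\{1,m_2\}$. We do not decide it in the remaining range, which includes $m_1=m_2=1$. Outside \eqref{regA} we obtain non-uniqueness only from special data, and we do not claim that the solutions are probabilistically strong.
\end{remark}

\section{Preliminaries}
\subsection{Notations and assumptions}
We write $(\nabla f)_{ik}=\partial_kf_i$ and $(\dv\Pi)_i=\partial_k\Pi_{ik}$, and we let $\PP$ remove the mean as well. The Littlewood--Paley blocks $\Delta_j$, $j\ge0$, cover the non-zero frequencies, and $S_j\triangleq\sum_{k<j}\Delta_k$. Bernstein's inequalities and the usual product laws \cite{BCD11} are used freely. We put $A\triangleq\operatorname{diag}(\Lambda^{2m_1},\Lambda^{2m_2})$.

In the additive case let $z(t)\triangleq\int_0^te^{-(t-s)A}dB(s)$ and $\theta_1=\theta_2\triangleq1$. In the multiplicative case let $z\triangleq0$ and $\Upsilon_k\triangleq e^{B_k-t/2}$. Replace $(u,b)$ by $(u/\Upsilon_1,b/\Upsilon_2)$, and set $\theta_1\triangleq\Upsilon_1$, $\theta_2\triangleq\Upsilon_2^2/\Upsilon_1$. In both cases, with $(u,b)=(v+z_1,\Xi+z_2)$, system \eqref{mhd} becomes
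\begin{equation}\label{path}
\partial_tv+\Lambda^{2m_1}v=\PP\dv(\theta_2b\otimes b-\theta_1u\otimes u),\qquad
\partial_t\Xi+\Lambda^{2m_2}\Xi=\theta_1\curl(u\times b).
\end{equation}
Almost surely $z\in L^2_tV\cap C^\epsilon_tH^\epsilon$ for small $\epsilon>0$. Under (N$_s$), also $z\in C_tH^{s'}$ for all $s'<s$ \cite{DZ14}.

\subsection{Continuation}
We use the usual compactness construction of martingale solutions \cite{FG95} in the following form.

\begin{lemma}\label{cont}
Let $\st$ be a bounded stopping time. Let $U^n$ be adapted processes on $[0,\st]$ with $U^n(0)\to\Uin$ in $H$, and with all moments in $L^\infty_tH\cap L^2_tH^\gamma$ bounded uniformly in $n$. Suppose that they solve \eqref{mhd} up to a drift which tends to zero in $L^1_tH^{-3}$, uniformly on $\Omega$. Then they have extensions such that, along a subsequence, $(U^n,B,\st)$ converges in law to $(U,B,\st)$, where $U$ is a martingale solution which lies in $L^2_tV$ after $\st$. If $U^n$ satisfies \eqref{energy}, stopped at $\st$, up to $o(1)$, then $U$ is a Leray--Hopf solution.
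\end{lemma}

\begin{proof}
After $\st$, replace the nonlinearity $\mathcal B(U)$ by $P_n\mathcal B(P_nU)$, where $P_n$ projects on frequencies at most $n$. This equation is globally well posed, and It\^o's formula gives the energy identity and the moment bounds. The equation gives equicontinuity in a negative Sobolev space. So the laws are tight in $C_tH^{-3}\cap L^2_{t,x}$. Skorokhod's theorem and lower semicontinuity finish the proof.
\end{proof}

\section{Proof of Theorem \ref{T2}}
In this section we add $e^{-tA}\Uin$ to $z$, so that $(v,\Xi)$ starts from zero. Fix a small $s>0$. We work on $[0,T]$ with a path for which
\begin{equation}\label{L}
\n z_{C^s_tH^s}+\n{\log\theta_1}_{C^s_t}+\n{\log\theta_2}_{C^s_t}\le L .
\end{equation}
For a pair $R=(R^v,R^\Xi)$, consisting of a symmetric matrix field and a vector field, put
\[
\cD R\triangleq(-\PP\dv R^v,\curl R^\Xi),\qquad \cN(U)\triangleq(\theta_1u\otimes u-\theta_2b\otimes b,\ \theta_1u\times b).
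\]
On mean-zero divergence-free pairs, $\cD$ has the right inverse
$\cD^{-1}(f,g)\triangleq-((\nabla+\nabla^T)\Delta^{-1}f,\curl\Delta^{-1}g)$, of order $-1$. A \emph{subsolution} is a pair $(U,R)$ with
\[
U=z+\int_0^te^{-(t-t')A}\cD(\cN(U)+R)\,dt'.
\]
Its \emph{size} is $\n v_{C^1_{t,x}}+[U]_2+[R]_1$, where
\[
[f]_p\triangleq\n f_{C_tL^p}+\sup\frac{\n{f(t,\cdot+y)-f(t',\cdot)}_{L^p}}{(|t-t'|+|y|)^\vartheta}.
\]
We also use the Morrey norm $|f|_*\triangleq\sup_{t,x,r\le1}r^{-\gamma}\n{f(t)}_{L^2(B_r(x))}$.

\begin{proposition}\label{step}
There are $\vartheta,\gamma\in(0,s)$, $p>1$ and $C_0>1$, depending only on $m_1,m_2,s$, and a constant $M$, depending also on $L$, such that the following holds. Let $(U,R)$ be a subsolution of size at most $N\in\mathbb N$. If $m_2\ge\frac54$, assume that $R^\Xi=0$ and $|u|_*+\n R_{C_tL^p}\le K_1$. If $N$ is large in terms of $K_1,L,T$, there is a subsolution $(U',R')$ of size at most $N^{C_0}$ such that
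\begin{align*}
\n{R'}_{C_tL^p}+\n{U'-U}_{C_tL^1}&\le N^{-1},\\
|u'-u|_*+\n{b'-b}_{C_tL^2}&\le M\n R_{C_tL^p}^{1/2}+N^{-1}.
\end{align*}
If $m_2\ge\frac54$, then $R'^\Xi=0$. The value of $(U',R')$ at time $t$ depends measurably on $(U,R,z,\theta)|_{[0,t]}$.
\end{proposition}

For $m_2\ge\frac54$ we solve the induction equation exactly, by the next lemma.

\begin{lemma}\label{linind}
Let $m_2\ge\frac54$, $|u|_*\le K_1$, $p_1\in(1,2]$, $f\in L^\infty_tL^{p_1}$ and $g\in C_tL^2$. The equation
$d=g+\int_0^te^{-(t-t')\Lambda^{2m_2}}\curl(\theta_1u\times d+f)dt'$
has a unique solution in $C_tL^2$, and $\n d_{C_tL^2}\lesssim_{K_1}\n g_{C_tL^2}+\n f_{L^\infty_tL^{p_1}}$.
\end{lemma}

\begin{proof}
Let $r=t^{1/2m_2}$. The kernel of $\nabla e^{-t\Lambda^{2m_2}}$ is bounded by a multiple of $k=(r+|x|)^{-4}$. By Cauchy--Schwarz,
\[
\n{k*(|u||d|)}_{L^2}\le\n{k*|u|^2}_{L^\infty}^{1/2}\n k_{L^1}^{1/2}\n d_{L^2}\lesssim r^{\gamma-5/2}|u|_*\n d_{L^2}.
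\]
Also $\n{k*|f|}_{L^2}\lesssim r^{1/2-3/p_1}\n f_{L^{p_1}}$. Both powers of $r$ are integrable in $t$, so Picard iteration converges.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}, assuming Proposition \ref{step}]
Let $\st$ be the first time at which the left side of \eqref{L}, computed on $[0,t]$, reaches $L$, capped at $T$. For large $L$ we have $\st>0$ and $\mathbf P(\st=T)>\varkappa$. Stop $z$ and $\theta$ at $\st$.

Fix a smooth non-zero $\mathbf e\in L^2_\sigma$ and a large constant $c$. Let $u_0=z_1+ct\mathbf e$. Let $b_0=z_2+ct\mathbf e$ if $m_2<\frac54$. Otherwise let $b_0$ be the solution of the induction equation given by Lemma \ref{linind}. Put $R_0=\cD^{-1}(\partial_t+A)(U_0-z)-\cN(U_0)$, with $R_0^\Xi=0$ in the second case. The size of $(U_0,R_0)$ has a deterministic bound; for $b_0$ see \S\ref{last}. So do $|u_0|_*$ and $\n{R_0}_{C_tL^p}$.

Take $K_1$ larger than $|u_0|_*+M\n{R_0}_{C_tL^p}^{1/2}+\n{R_0}_{C_tL^p}+2$, and then take $N_0$ large. Iterate Proposition \ref{step} with $N_{q+1}=N_q^{C_0}$, where we may assume $C_0\in\mathbb N$. The condition involving $K_1$ persists. For $q\ge1$,
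\[
\n{U_{q+1}-U_q}_{C_tL^2}\lesssim N_{q-1}^{-1/2},\qquad [U_{q+1}-U_q]_2\le2N_{q-1}^{C_0^2}.
\]
By interpolation $U_q$ converges in $C_tH^{\gamma'}$ for some $\gamma'>0$, with a deterministic bound. The limit $U$ is adapted, solves \eqref{path} on $[0,\st]$, and satisfies $\n{U-U_0}_{C_tL^1}\le1$. Large $c$ gives the lower bounds at time $T$.

To obtain a global solution, restart at $\st$, where the new datum has a deterministic bound in $H^{\gamma'}$, and repeat. Choose $L$ so that each stage lasts time $T$ with conditional probability at least $\frac12$. The total length is then infinite almost surely.

Alternatively, continue $U$ after $\st$ by Lemma \ref{cont}. This gives an admissible martingale solution with $\varkappa K^2\le\mathbb E\n{u(T)}_{L^2}^2<\infty$. Since $K$ is arbitrary, there are infinitely many laws. For a general datum in $H$, follow a Leray--Hopf solution up to a time $t_1<T$ at which $U(t_1)\in V$ almost surely. Apply the construction from $t_1$ on an event $\{\n{U(t_1)}_V\le L\}$ of probability at least $\frac12$, and continue by Lemma \ref{cont}.
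\end{proof}

\subsection{Proof of Proposition \ref{step}}
\subsubsection{Choice of parameters}
Let $\bar m=\max\{m_1,m_2\}$ if $m_2<\frac54$, and $\bar m=m_1$ otherwise. By \eqref{regA} and \eqref{diag} we can fix $\omega>0$ with
\begin{equation}\label{omega}
4(\bar m-1)<\omega<\frac2{7-4m_2^*}\le1 .
\end{equation}
Fix a small $\eta\in(0,1-\omega)$, and a small $\vartheta$ as in \S\ref{last}. Put
\[
\ell=N^{-C_1},\qquad\tau=N^{-C_2},\qquad\sigma=N^{C_3},\qquad\lambda=N^{C_4},
\]
where each integer $C_i$ is large in terms of the earlier choices. Finally we choose $C_0$ large, and then $p-1$ and $\gamma$ small. We call a quantity \emph{negligible} if it is at most $N^{-10}$. All norms are uniform in time.

\subsubsection{Mollification}
Extend $R$ and $\theta_k$ to $t<0$ by their initial values. Mollify them at scale $\ell$, using only the past, to get $R_\ell$ and $\theta_{k,\ell}$. The errors in $L^1$ and $L^\infty$, respectively, are $O(N\ell^\vartheta)$ and hence negligible. Let $J\triangleq\operatorname{diag}(1,(\theta_{1,\ell}/\theta_{2,\ell})^{1/2})$.

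To a positive orthonormal frame $\xi=(e_1,e_2,e_3)$ attach $\bar Q_\xi\triangleq(e_1\otimes e_1,e_3)$. Modulo multiples of $(I,0)$, these points span the space of pairs and have Haar mean zero. So $0$ is interior to their convex hull. By density, the same holds for finitely many rational frames whose vectors $e_3$ are pairwise non-parallel. Hence there are linear forms $l_\xi$ and constants $c_\xi>2\n{l_\xi}$ such that $\sum c_\xi\bar Q_\xi=0$ and $\sum l_\xi(R)\bar Q_\xi=R$, modulo $(I,0)$.

Let $\chi=\chi(t)\in[0,1]$ be a cutoff at scale $\tau$, which vanishes for $t\le\tau$ and equals $1$ for $t\ge2\tau$. Define
\[
a_\xi\triangleq\chi\Big(c_\xi\big(N^{-20}+|J^{-1}R_\ell|^2\big)^{1/2}+l_\xi(J^{-1}R_\ell)\Big)^{1/2}.
\]
Then $\cD\sum a_\xi^2J\bar Q_\xi=\cD(\chi^2R_\ell)$ and $\n{a_\xi^2}_{L^p}\lesssim\n R_{L^p}+N^{-10}$. Below, $C_a$ denotes a fixed power of $\tau^{-1}$ which bounds all derivatives of $a_\xi$ and $\theta_{k,\ell}$ that occur.

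\subsubsection{Perturbation}
Put
\[
r_1=\lambda^{\eta-1},\quad r_2=\lambda^{-\omega},\quad r_3=\lambda^{-1},\quad\mathcal V=r_1r_2r_3,\quad\mu=\lambda^{1+\omega/2},\quad\mu'=\mu\lambda^{-\omega-\eta}.
\]
Fix $\phi_0\in C_c^\infty((-1,1)^3)$ with $\int(\partial_3^2\phi_0)^2=(2\pi)^3$. For each frame let $\psi$ be the periodization of $\mathcal V^{-1/2}(\partial_3^2\phi_0)(y_1/r_1,y_2/r_2,y_3/r_3)$, where $y_i=y\cdot e_i$. Let $\psi'\triangleq\psi(\cdot-3r_1e_1)$, so that $\psi\psi'=0$. If $m_2<\frac54$, set
\[
\Psi_\xi\triangleq(\psi e_1+\psi'e_2,\ \psi e_2),\qquad Q_\xi\triangleq\big(\psi^2e_1\otimes e_1+(\psi'^2-\psi^2)e_2\otimes e_2,\ \psi^2e_3\big).
\]
Thus $Q_\xi$ is the value of $\cN(\Psi_\xi)$ for $\theta_k=1$, and its mean is $\bar Q_\xi$. If $m_2\ge\frac54$, set $\Psi_\xi\triangleq(\psi e_1,0)$ and $Q_\xi\triangleq(\psi^2e_1\otimes e_1,0)$, and drop the second component of $\bar Q_\xi$. In both cases $\Psi_\xi=\partial_{y_3}^2\Phi_\xi$, where $\Phi_\xi$ is built in the same way from $r_3^2\phi_0$.

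Write $\tilde f(t,x)\triangleq f(\sigma(x-\mathbf ct))$ with $\mathbf c\triangleq\mu e_1+\mu'e_2$. With $\Theta\triangleq\operatorname{diag}(\theta_{1,\ell}^{-1/2},\theta_{2,\ell}^{-1/2})$, define
\[
W^0\triangleq\sum\Theta a_\xi\tilde\Psi_\xi,\qquad W^p\triangleq-\sigma^{-2}\curl\curl\sum\Theta a_\xi\tilde\Phi_\xi .
\]
Since $\Phi_\xi\perp e_3$ and $r_3/r_1,\,r_3/r_2\le\lambda^{-\eta}$, we have $\n{W^p-W^0}_{L^2}\lesssim C_a\lambda^{-\eta}$. Covering a ball by period cells gives
\[
\int_{B_r}a_\xi^2|\tilde\Psi_\xi|^2\lesssim
\begin{cases}r^{3-3/p}\n{a_\xi^2}_{L^p}+C_a\sigma^{-1}r^3,&r\ge\sigma^{-1},\\ C_a\min\{\sigma^{-3},(\lambda r)^3\},&r\le\sigma^{-1}.\end{cases}
\]
If $2\gamma\le3-3/p$ and $\lambda^{2\gamma}\le\sigma$, this yields
\begin{equation}\label{W0}
|W^0|_*\lesssim\n R_{L^p}^{1/2}+N^{-5}.
\end{equation}
The same argument with $p=1$ gives $\n{W^0}_{L^2}^2\lesssim N$. For fixed $q<2$, the norm $\n{W^0}_{L^q}\lesssim C_a\mathcal V^{1/q-1/2}$ is negligible.

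Let $\cD_0\triangleq(-\dv,\curl)$. The corrector $W^c$ solves
\[
(\partial_t+A)W^c=\sum\PP(a_\xi^2J\cD_0\tilde Q_\xi)-\cD((1-\chi^2)R_\ell),\qquad W^c(0)=0 .
\]
We claim that $\n{W^c}_{L^2}$ is negligible. The last source contributes at most $C\tau\sup_t\n{R_\ell}_{C^1_x}$, which is negligible.

For the first source, extend $a_\xi^2J$ periodically in time with comparable norms, and expand it in modes $e^{i(\nu t+j\cdot x)}$. For fixed $(\nu,j)$, distinct Fourier modes $k\ne0$ of $Q_\xi$ give orthogonal contributions. With $m=m_1$ or $m_2$, the time integral of such a mode is bounded by
\[
\frac{C}{1+|\nu-\sigma\mathbf c\cdot k|+|\sigma k+j|^{2m}}\lesssim\frac{(1+|\nu|+|j|)^{1+2m}}{|\mathbf c\cdot k|+|k|^{2m}} .
\]
It is therefore enough to bound
\[
\mathfrak S\triangleq\sum_{k\ne0}\frac{|\widehat{\dv Q^v_\xi}(k)|^2}{(|\mathbf c\cdot k|+1)^2}+\sum_{k\ne0}\frac{|\widehat{\curl Q^\Xi_\xi}(k)|^2}{(|\mathbf c\cdot k|+|k|^{2m_2})^2}
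\]
by a negative power of $\lambda$, since the contribution to $\n{W^c}_{L^2}$ is at most $C_a\sigma\mathfrak S^{1/2}$.

The components $k_i=k\cdot e_i$ lie in a fixed lattice, and $|\widehat{\psi^2}(k)|\lesssim_n(1+\sum r_i|k_i|)^{-n}$ for all $n$. So we may discard the modes with $|k_2|>\lambda^{\omega+\eta/2}$. For the others, $\mu'|k_2|\ll\mu$, whence $|\mathbf c\cdot k|\gtrsim\mu|k_1|+\mu'|k_2|$. Moreover,
\[
|\widehat{\dv Q_\xi^v}|\lesssim(|k_1|+r_1|k_1||k_2|)|\widehat{\psi^2}|\lesssim|k_1||\widehat{\psi^2}|,\qquad
|\widehat{\curl Q_\xi^\Xi}|\le(|k_1|+|k_2|)|\widehat{\psi^2}|.
\]
The terms with $|k_1|$ contribute $O(\mu^{-2}\n{\psi^2}_{L^2}^2)=O(\mu^{-2}\mathcal V^{-1})=O(\lambda^{-\eta})$.

The term with $|k_2|$ occurs only if $m_2<\frac54$. Put $\mathfrak b=\mu'|k_2|+(|k_2|+|k_3|)^{2m_2}$. For $k_2\ne0$,
\[
\sum_{k_1}(\mu|k_1|+\mathfrak b)^{-2}\lesssim\mathfrak b^{-2}+(\mu\mathfrak b)^{-1}\lesssim(\mu'|k_2|\mathfrak b)^{-1}.
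\]
Hence this term is at most
\[
\frac C{\mu'}\sum_{0<|k_2|\le\lambda^{\omega+\eta/2}}\ \sum_{k_3}\frac{|k_2|}{\mathfrak b\,(1+r_3|k_3|)^2}.
\]
Using $\mathfrak b\ge\mu'|k_2|$, it is $O(\lambda^{2\omega-1+3\eta})$. If $m_2\ge\frac34$, we use $\sum_{k_3}\mathfrak b^{-1}\lesssim|k_2|^{1-2m_2}$ instead, and get $O(\lambda^{\omega(7/2-2m_2)-1+3\eta})$. The relevant exponent is negative by \eqref{omega}, for small $\eta$. This proves the claim.

Set $W=(w,d)\triangleq W^p+W^c$ and $U'\triangleq U+W$. The $C^1_{t,x}$ norms of $W$ and $W^0$ are bounded by a power of $N$. Since $|f|_*\lesssim\n f_{L^2}^{1-2\gamma/3}\n f_{L^\infty}^{2\gamma/3}$, the bound \eqref{W0} holds for $W$ if $\gamma$ is small. Also $\n W_{L^q}\lesssim N^{-10}$ for fixed $q<2$.

\subsubsection{Reynolds stress}
Let $R_{\rm lin}\triangleq\cD^{-1}(\partial_t+A)W^p$. Define
\[
R_{\rm osc}\triangleq\cD^{-1}\sum\Big(\cD\big(a_\xi^2J(\tilde Q_\xi-\bar Q_\xi)\big)-\PP(a_\xi^2J\cD_0\tilde Q_\xi)\Big).
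\]
Then $(U',R')$ is a subsolution, where
\begin{align*}
R'\triangleq{}&(R-R_\ell)+R_{\rm lin}-R_{\rm osc}+\Big(\sum a_\xi^2J\tilde Q_\xi-\cN(W)\Big)\\
&-\big(\cN(U+W)-\cN(U)-\cN(W)\big).
\end{align*}
We estimate $R_{\rm lin}$ and $R_{\rm osc}$ in $L^{\bar p}$, where $\bar p>1$ is so close to $1$ that $\mathcal V^{1/\bar p-1}\le2$ after replacing $2$ by $N$; this factor $N$ is absorbed in $C_a$.

A time derivative of $\tilde\Phi_\xi$ costs $\sigma\mu/r_1$. Hence
\[
\n{R_{\rm lin}}_{L^{\bar p}}\lesssim C_a\mathcal V^{1/2}\big(\mu r_3/r_1+(\sigma\lambda)^{2\bar m-1}\big)
=C_a\big(\lambda^{-\eta/2}+\sigma^{2\bar m-1}\lambda^{2\bar m-2-\omega/2+\eta/2}\big).
\]
This is negligible by \eqref{omega}.

In $R_{\rm osc}$, an operator of order $-1$ acts on products of $\nabla a_\xi^2$ with $\tilde Q_\xi-\bar Q_\xi$. Write the latter as $\sigma^{-1}\dv$ of a rescaled copy of $\nabla\Delta^{-1}(Q_\xi-\bar Q_\xi)$, and use the product rule. This gives $\n{R_{\rm osc}}_{L^{\bar p}}\lesssim C_a\sigma^{-1}$.

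Boxes from different frames have non-parallel thin directions, so they meet in volume $O(r_3^2r_2)$. Thus $\n{|\tilde\Psi_\xi||\tilde\Psi_{\xi'}|}_{L^1}\lesssim r_3/r_1=\lambda^{-\eta}$ for $\xi\ne\xi'$. Together with the bounds for $\theta_k-\theta_{k,\ell}$ and $W-W^0$, this shows that the fourth term of $R'$ is $O(N^{-9})$ in $L^1$.

Finally, $[U]_2\le N$ gives $\n U_{L^q}\lesssim N$ for some $q=q(\vartheta)>2$. So the last term is $O(N^{-9})$ in $L^{p_1}$, for some $p_1=p_1(\vartheta)>1$.

Altogether $\n{R'}_{L^1}\lesssim N^{-9}$. The formulas show that the size of $(U',R')$ is at most a power $N^{C_0}$. The size controls $R'$ in some $L^{p_0}$ with $p_0>1$, so interpolation gives the bound in $L^p$. This proves the proposition for $m_2<\frac54$.

\subsubsection{The case $m_2\ge\frac54$}\label{last}
Here $d=0$ and $R'^\Xi=-\theta_1w\times b$, which is $O(N^{-9})$ in $L^{p_1}$. The norm $|u'|_*$ is bounded in terms of $K_1$ and $L$. Replace $b$ by the exact solution $b'$ of the induction equation with velocity $u'$. Lemma \ref{linind} gives $\n{b'}_{L^2}\lesssim1$ and $\n{b'-b}_{L^2}\lesssim N^{-9}$. The new $R'^\Xi$ is zero, and $R'^v$ changes by $\theta_2(b'\otimes b'-b\otimes b)$.

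It remains to bound $[b']_2$. The field $u'=z_1+v'$ is bounded by a power of $N$ in some $L^q$ with $q=q(s)>2$. Hence so is $u'\times b'$ in some $L^{q'}$ with $q'=q'(s)>1$. By Duhamel's formula, $b'-z_2$ obeys such a bound in $C^\vartheta_tH^\vartheta$ for some $\vartheta=\vartheta(s,m_2)>0$. This is how $\vartheta$ is chosen. We conclude by interpolation as before. \qed

\section{Proof of Theorem \ref{T3}}
\subsection{Choice of parameters and of the datum}
Write $\alpha=m_1$ and $\beta=m_2$. Fix $\zeta$ with $2\beta<\zeta<\min\{2\alpha,5-2\alpha\}$, and put
\[
q\triangleq\frac\zeta{2\beta}>1,\quad\kappa\triangleq\alpha-1+\frac\zeta2<\frac32,\quad h\triangleq t^{1/2\beta},\quad\ell\triangleq t^{1/\zeta},\quad L\triangleq t^{1/2\alpha}.
\]
For small $t$ we have $h=\ell^q\ll\ell\ll L$. These are the resistive length, the size of the active region, and the viscous length.

Let $\mathbf p_1,\dots,\mathbf p_6$ be a generic rotation of the vectors $(e_i\pm e_k)/\sqrt2$, $i<k$. The matrices $\mathbf p_j\otimes\mathbf p_j$ form a basis of the symmetric matrices and sum to $2I$. There are pairwise non-parallel unit vectors $\nu_j\in\R^2$ with $(\nu_j,0)\perp\mathbf p_j$. Let $f=f(\varsigma)$ solve
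\[
f'^2+((1-q)f-\varsigma f')^2=1,\qquad f(0)=0,\quad f'(0)=1,
\]
near $0$. Put $y\triangleq(x_1,x_2)/x_3$ and $\phi_j\triangleq x_3^{1-q}f(\nu_j\cdot y)$. In a narrow cone $\mathcal C=\{x_3>0,\ |y|<\varrho\}$,
\begin{equation}\label{eik}
|\nabla\phi_j|=x_3^{-q},\qquad|\nabla(\phi_j\pm\phi_l)|\approx x_3^{-q}\quad(j\ne l).
\end{equation}
Let $k_j\triangleq x_3^q\nabla\phi_j$, and let $\mathbf p_j(y)$ be the projection of $\mathbf p_j$ on $k_j^\perp$. For small $\varrho$ and $c_0$, every symmetric matrix $Y$ with $|Y-I|\le c_0$ equals $\sum\Gamma_j(y,Y)^2\mathbf p_j(y)\otimes\mathbf p_j(y)$, with $\Gamma_j$ smooth.

\begin{lemma}\label{buckle}
There are a symmetric matrix field $S$, a function $P\ge0$, and vector fields $a_j\perp k_j$ with the following properties. They are smooth on $\R^3\setminus\{0\}$, supported in a closed subcone of $\mathcal C$, and homogeneous of degrees $-2\kappa$, $-2\kappa$, $-\kappa$. They satisfy
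\[
\dv S=0,\qquad Se_3=0,\qquad\Sigma\triangleq PI+S=\tfrac12\sum a_j\otimes a_j .
\]
Moreover, for some divergence-free $\eta\in C_c^\infty(\R^3)$,
\[
\mathcal W(\eta)\triangleq\int e^{-2x_3^{-\zeta}}(\nabla\eta\,\Sigma+P\nabla\eta^T):\nabla\eta\,dx<0 .
\]
\end{lemma}

\begin{proof}
Take $\chi\in C_c^\infty(\{|y|<\varrho\})$ equal to $1$ near $0$, and $\varepsilon\in(0,1)$. Let $\psi=-x_3^{2-2\kappa}\chi(y)(y_2^2+\varepsilon^2)^{1/2}$. Put $S_{11}=\partial_2^2\psi$, $S_{22}=\partial_1^2\psi$, $S_{12}=S_{21}=-\partial_1\partial_2\psi$, and let the other entries vanish.

Let $\rho_\varepsilon=\varepsilon^2(y_2^2+\varepsilon^2)^{-3/2}$. Take $\tilde\chi\in C_c^\infty(\{|y|<\varrho\})$ equal to $1$ near $\operatorname{supp}\chi$. Take a smooth $\hat\chi\ge0$ which vanishes near $0$ and equals $1$ on $\operatorname{supp}\nabla\chi$. Put $P=Cx_3^{-2\kappa}\tilde\chi^2(\rho_\varepsilon+\hat\chi)$. For $C$ large and independent of $\varepsilon$ we have $|S|\le c_0P$. So we can define $a_j=\sqrt{2P}\,\Gamma_j(y,I+S/P)\,\mathbf p_j(y)$.

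Near the axis, $S=-x_3^{-2\kappa}\rho_\varepsilon e_1\otimes e_1$ and $P=Cx_3^{-2\kappa}\rho_\varepsilon$. For $\eta$ supported near $(0,0,1)$ it follows that
\[
\lim_{\varepsilon\to0}\mathcal W(\eta)=2\int_{\{x_2=0\}}e^{-2x_3^{-\zeta}}x_3^{1-2\kappa}\Big(\tfrac C2|\nabla\eta+\nabla\eta^T|^2-|\partial_1\eta|^2\Big)dx_1dx_3 .
\]
Take a non-zero bump function $g(x_1,x_3)$, and let $\Delta'=\partial_1^2+\partial_3^2$. Let $\Phi$ be $g+\frac12x_2^2\Delta'g$ times a cutoff in $x_2$. The field $\eta=(-\partial_1\partial_2\Phi,\Delta'\Phi,-\partial_3\partial_2\Phi)$ is divergence-free. On $\{x_2=0\}$ it satisfies $\nabla\eta+\nabla\eta^T=0$ and $\partial_1\eta=(0,\partial_1\Delta'g,0)\not\equiv0$. The limit is negative, and we fix a small $\varepsilon$.
\end{proof}

Let $\chi_0(x_3)$ be smooth, equal to $1$ for $x_3\le\frac12$ and to $0$ for $x_3\ge1$. For an amplitude $D>0$, chosen below, define
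\begin{equation}\label{datum}
\bin\triangleq\sqrt D\curl\sum_j\chi_0\frac{a_j\times\nabla\phi_j}{|\nabla\phi_j|^2}\sin\phi_j=\sqrt D\sum_j(\chi_0a_j\cos\phi_j+a_j'\sin\phi_j).
\end{equation}
Here $|\nabla^ka'_j|\lesssim|x|^{q-1-\kappa-k}$. Since $\kappa<\frac32$, the periodization of $\bin$ belongs to $L^2_\sigma$.

\subsection{Linear instability}
Let $\cH\triangleq\nabla\Lambda^{-2\alpha}\PP\dv$ on $\R^3$. Its kernel is homogeneous of degree $2\alpha-5\in(-3,0)$. The corresponding operator $\cH_\T$ on $\T^3$ has the same kernel up to a smooth function, away from the non-zero lattice points. For matrix fields $E,F$ put
\[
\cL_t(E,F)\triangleq De^{-2tx_3^{-\zeta}}\Big(E\Sigma+PE^T+2\beta tx_3^{-\zeta}\sum_j(k_j\cdot Fk_j)\,a_j\otimes a_j\Big).
\]
Then $|\cL_t(E,F)|\lesssim(\ell+|x|)^{-2\kappa}(|E|+|F|)$. We shall find that the deformation of the fluid approximately solves
\begin{equation}\label{lin}
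\partial_tE=\cH\cL_t(E,F),\qquad\partial_t(tF)=E .
\end{equation}
We study \eqref{lin} in the space $C_0$ of continuous fields vanishing at infinity.

\begin{proposition}\label{inst}
For every $\gamma>0$ there is $D>0$ such that the following holds.
\begin{enumerate}
\item For each $\epsilon>0$, the propagator of \eqref{lin} from $t'$ to $t\ge t'$ has norm at most $C_\epsilon(t/t')^{\gamma+\epsilon}$.
\item There is a real solution $(E^*,F^*)$ on $(0,\infty)$ with $\n{(E^*,F^*)}_{L^\infty}\lesssim t^\gamma$ and $\limsup_{t\to0}t^{-\gamma}\n{E^*}_{L^\infty}>0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $\cH\cL_1(E,F)=D(\mathcal AE+\mathcal BF)$. Since $2\alpha-2<2\kappa<3$, the operators $\mathcal A,\mathcal B$ map bounded sets of $L^\infty$ to equicontinuous families of size $O((1+|x|)^{-\zeta})$. So they are compact on $C_0$.

Because $2\kappa-(2\alpha-2)=\zeta$, system \eqref{lin} is autonomous in the variables $\tau=\log t$ and $x'=x/\ell$. With $\mathcal Y=\zeta^{-1}x'\cdot\nabla$ it reads
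\[
\partial_\tau E=\mathcal YE+D(\mathcal AE+\mathcal BF),\qquad\partial_\tau F=\mathcal YF-F+E .
\]
For $D=0$ it generates a contraction semigroup. By Lemma \ref{spec}(1), the positive part $\gamma(D)$ of its growth bound is either zero or the real part of an eigenvalue.

Let $\mathcal R_\lambda=(\lambda-\mathcal Y)^{-1}$. The eigenvalues with $\operatorname{Re}\lambda>0$ are the points at which $I-D\mathcal T(\lambda)$ is not invertible, where $\mathcal T(\lambda)=\mathcal R_\lambda(\mathcal A+\mathcal B\mathcal R_{\lambda+1})$. As $|\lambda|\to\infty$ in $\operatorname{Re}\lambda\ge\epsilon$, we have $\mathcal R_\lambda\to0$ strongly, and so $\mathcal T(\lambda)\to0$ in norm. By Lemma \ref{spec}(2), $\gamma(D)$ is continuous. Also $\gamma(0)=0$.

Next we show that $\mathcal A$ has a positive eigenvalue. The coefficients of $\mathcal W$ lie in $L^{3/(2\alpha-2)}\cap L^\infty$. By the Sobolev and Rellich theorems, $\mathcal W$ is a compact symmetric form on the divergence-free fields in $\dot H^\alpha(\R^3)$. By Lemma \ref{buckle}, there are $\lambda_0>0$ and $\eta\ne0$ such that $E=\nabla\eta\in L^{6/(5-2\alpha)}$ solves $\lambda_0E=\mathcal AE$. The coefficients also lie in $L^r$ for some $r<3/(2\alpha-2)$. So each application of the H\"older and Hardy--Littlewood--Sobolev inequalities lowers the reciprocal integrability exponent of $E$ by a fixed amount. After finitely many steps $E\in L^\infty$, and then $E\in C_0$.

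As $D\to\infty$, we have $D\mathcal R_{D\lambda}\to\lambda^{-1}$ strongly. Hence $D\mathcal T(D\lambda)\to\lambda^{-1}\mathcal A$ in norm, locally uniformly in $\operatorname{Re}\lambda>0$. By Lemma \ref{spec}(2) there is an eigenvalue $D(\lambda_0+o(1))$. So $\gamma(D)\to\infty$, and we can choose $D$ with $\gamma(D)=\gamma$.

This gives (1). For (2) take $\operatorname{Re}\,[t^\lambda(E_\lambda,F_\lambda)(x/\ell)]$, where $(E_\lambda,F_\lambda)$ is an eigenvector with $\operatorname{Re}\lambda=\gamma$, normalized so that $\operatorname{Re}E_\lambda\ne0$.
\end{proof}

\subsection{Approximate solutions}
Fix $s_1\in(\frac32,s-1)$. For small $\delta>0$ define $p_\pm$, $r_\pm$, $\sigma_\pm$ by
\[
\frac3{p_\pm}=\alpha-1\pm\delta,\qquad r_\pm=\frac{p_\pm}2,\qquad h^{-\sigma_\pm}=t^{-1/2}\ell^{\pm\delta}.
\]
Thus $\sigma_\pm=\beta(1\mp2\delta/\zeta)$. Since $\beta<\min\{\alpha,\frac54\}$, we can fix $\delta$ so that
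\begin{gather*}
1<r_+<r_-<p_+<p_-<\infty,\qquad0<\sigma_\pm<\min\{2,2\beta,1+3/p_\pm\},\\
(q+2)\delta<\zeta,\qquad\delta<\min\{\tfrac13,s_1-\tfrac32\}.
\end{gather*}
The letter $\epsilon_0$ denotes positive exponents that depend only on the choices made so far. We fix $\gamma>0$ smaller than the finitely many $\epsilon_0$ that occur, and then take $D$ from Proposition \ref{inst}. The letter $\epsilon$ denotes positive exponents that may depend on $\gamma$. Implicit constants may depend on $\gamma$ and $D$.

We measure a stress on $\T^3$ at time $t$ by
\[
|\Pi|_t\triangleq\max_\pm\sup_{j\ge0}\ t\,\ell^{\mp2\delta}(1+2^j\ell)^{-\delta}2^{-j}\n{\Delta_j\PP\dv\Pi}_{L^{r_\pm}} .
\]
If $|\Pi|\le(\ell+|x|)^{-2\kappa}(1+|x|/\ell)^\delta$, then $|\Pi|_t\lesssim1$. In particular $\Pi^*\triangleq\chi_0^2\cL_t(E^*,F^*)$ satisfies
\[
|\Pi^*|_t+\sup_j|S_j\Pi^*|_t\le K_0t^\gamma
\]
for some $K_0$. Let $v^*\triangleq\int_0^te^{-(t-t')\Lambda^{2\alpha}}\PP\dv\Pi^*dt'$.

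We translate all fields, including $z$, to the frame of the fluid particle $x_0(t)$ that starts at the origin. In this frame $\dot x_0=\theta_1u(t,0)$. With $\bu\triangleq\theta_1(u-u(t,0))$ and $f\triangleq\theta_1\curl(u\times z_2)$, system \eqref{path} becomes
\begin{align}
&\partial_tv+\Lambda^{2\alpha}v=\PP\dv\Pi,\qquad\Pi\triangleq\theta_2b\otimes b-\theta_1(u\otimes u-v\otimes u(t,0)),\label{mom}\\
&\partial_t\Xi+\bu\cdot\nabla\Xi+\Lambda^{2\beta}\Xi=\Xi\cdot\nabla\bu+f .\label{ind}
\end{align}
Given $c\in[0,1]$ and $n\in\mathbb N$, the $n$th approximation starts from $v=0$, $\Xi=S_J\bin$. For $t<1/n$ we replace $\Pi$ in \eqref{mom} by $cS_J\Pi^*$. The index $J=J(n)\ge n$ is taken large below. Let $\st$ be the first time at which $\n{z(t)}_{H^{s_1+1}}+\sum_k\n{\log\theta_k}_{C^{1/3}[0,t]}$ reaches $1$, capped at a small deterministic $t_*$. Then $\st>0$ almost surely.

The approximation has a unique, hence adapted, local solution in $H^{s_1}$. It persists while $\n u_{W^{1,\infty}}$ is bounded. Indeed, before $1/n$ the field $v$ is prescribed and smooth. Afterwards, since $\alpha>1$, the Kato--Ponce inequality gives
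\[
\frac d{dt}\n{(v,\Xi)}_{H^{s_1}}^2+\n v_{H^{s_1+\alpha}}^2\lesssim(1+\n{\nabla u}_{L^\infty}+\n{(u,\Xi)}_{L^\infty}^2)(1+\n{(v,\Xi)}_{H^{s_1}}^2).
\]
The norm $\n\Xi_{L^\infty}$ is controlled by \eqref{duh} and \eqref{Qp} below with $p=\infty$. Uniqueness follows from the $L^2$ estimate for differences, because $\nabla b\in L^3$.

\begin{proposition}\label{apriori}
There are $t_*,\epsilon,C>0$, independent of $n$ and $c$, such that the approximations exist on $[0,\st]$ and satisfy
\begin{align*}
&\n{\nabla v}_{L^\infty}+\ell^\delta\n{\nabla v}_{C^\delta}\le Ct^{\gamma-1}&&(0<t\le\st),\\
&\n{\nabla v-c\nabla v^*}_{L^\infty}\le Ct^{\gamma+\epsilon-1}&&(2/n\le t\le\st).
\end{align*}
Moreover, $\mathfrak a\triangleq\limsup_{t\to0}t^{1-\gamma}\n{\nabla v^*}_{L^\infty}\in(0,\infty)$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{T3}, assuming Proposition \ref{apriori}]
Consider first $t\le\st\wedge\frac1n$. From \eqref{ind},
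\[
\frac d{dt}\n\Xi_{L^2}^2+2\n\Xi_{\dot H^\beta}^2\lesssim t^{\gamma-1}(1+\n\Xi_{L^2}^2).
\]
For $3/r=\alpha+\frac12$ we have $L^r\subset H^{1-\alpha}$. Since $\zeta<5-2\alpha$, also $\n{\Pi^*}_{L^r}\lesssim t^{\gamma-1/2}$. So $v\to0$ in $L^\infty_tL^2\cap L^2_tH^\alpha$ on this interval as $n\to\infty$. Consequently the approximations satisfy \eqref{energy} up to $o(1)$ on this interval. Their defect in \eqref{mhd} tends to zero in $L^1_tH^{-3}$, because the stresses are bounded in $L^1$ and $|\dot x_0|\lesssim t^{\gamma-1}$.

From $\st\wedge\frac1n$ to $\st$ they are strong solutions. It\^o's formula therefore gives the energy identity and the moment bounds there. Lemma \ref{cont} yields a Leray--Hopf solution from $(0,\bin)$.

For fixed $t<\st$, the $C^\delta$ bound makes $\nabla v(t)$ converge uniformly in the Skorokhod representation. The norms are translation invariant. Hence, in the limit,
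\[
\big|\,\n{\nabla v(t)}_{L^\infty}-c\n{\nabla v^*(t)}_{L^\infty}\big|\le Ct^{\gamma+\epsilon-1}\qquad(0<t<\st).
\]
Since $\nabla z_1$ is bounded and $\Upsilon_1\to1$ as $t\to0$, this gives \eqref{germ}.
\end{proof}

\subsection{Proof of Proposition \ref{apriori}}
We argue by continuity. Assume that
\begin{equation}\label{boot}
|\Pi(t')|_{t'}\le2K_0t'^\gamma\qquad\text{for }t'<t,
\end{equation}
where $\Pi$ is the stress actually used in \eqref{mom}. This holds for $t\le1/n$. We shall prove that
\begin{equation}\label{goal}
|\Pi(t)-c\Pi^*(t)|_t\lesssim t^{\gamma+\epsilon}\qquad\text{if }t\ge1/n .
\end{equation}
For small $t_*$ this improves \eqref{boot}, so \eqref{boot} holds up to $\st$.

\subsubsection{The velocity}
By Bernstein's inequality, for $p\ge r_-$,
\begin{equation}\label{HPi}
2^{3j/p}\n{\Delta_j\cH_\T\Pi}_{L^p}\lesssim t^{-1}|\Pi|_t\min\{(2^j\ell)^{2\delta},(2^j\ell)^{-\delta}\}.
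\end{equation}
For $p\ge r_+$ the same holds with the minimum replaced by $(2^j\ell)^{2\delta}(1+2^j\ell)^\delta$. In particular $\n{\cH_\T\Pi}_{L^\infty}\lesssim t^{-1}|\Pi|_t$.

We have $\nabla v=\int_0^t\Lambda^{2\alpha}e^{-(t-t')\Lambda^{2\alpha}}\cH_\T\Pi\,dt'$. Split the integral at $t/2$. On the first half use \eqref{HPi} with the bound $(2^j\ell)^{2\delta}$, or its version for $r_+$, and the factor $e^{-c(2^jL)^{2\alpha}}$. We find that $\Delta_j\nabla v$ obeys the same bounds as $\Delta_j\cH_\T\Pi$, with $t^\gamma$ in place of $|\Pi|_t$ and with the extra factor $\min\{1,(2^jL)^{2\alpha}\}$. Summing in $j$,
\begin{align}
&\n{\nabla v}_{B^{3/p_+}_{p_+,1}}+\ell^\delta\n{\nabla v}_{C^\delta}\lesssim t^{\gamma-1},\label{v1}\\
&\n v_{L^p}\lesssim t^{\gamma-1}L^{1+3/p}(\ell/L)^{2\delta}\quad(p\ge r_+),\qquad
\n{\Lambda^{-2\alpha}\nabla v}_{L^\infty}\lesssim t^\gamma(\ell/L)^{2\delta}.\label{v2}
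\end{align}
The Besov norm in \eqref{v1} controls the norms in $B^{3/p_-}_{p_-,1}$ and in $L^\infty$. The field $\bu$ also satisfies \eqref{v1}, and $\n f_{L^\infty}\lesssim t^{\gamma-1}$.

Inertia is a lower-order effect, in two ways. First, \eqref{v2} gives $\n v_{L^\infty}\n v_{L^{r_\pm}}\lesssim t^{2\gamma-1}\ell^{\pm2\delta}$ and $\n v_{L^\infty}\lesssim t^{\gamma-1}\ell^{2\delta}L^{1-2\delta}$. Hence, for $t\ge1/n$,
\begin{equation}\label{conv}
|\Pi-\theta_2b\otimes b|_t\lesssim t^{2\gamma}+t^{\epsilon_0}.
\end{equation}
Second, put $E^\sharp\triangleq\int_0^t\cH_\T\Pi\,dt'$ and $F^\sharp\triangleq t^{-1}\int_0^tE^\sharp dt'$. Integrating \eqref{mom} in time gives
\begin{equation}\label{quasi}
\int_0^t\nabla v\,dt'=E^\sharp-\Lambda^{-2\alpha}\nabla v=E^\sharp+O(t^{\gamma+\epsilon}).
\end{equation}

Let $X$ be the flow of $\bu$, so that $X(t,0)=0$. Put
\[
G\triangleq(\nabla\bu)\circ X,\qquad E\triangleq\int_0^tG\,dt',\qquad F\triangleq t^{-1}\int_0^tE\,dt' .
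\]
Fix $0<\vartheta<\min\{\delta,\beta,\gamma\zeta\}$. From \eqref{v1},
\begin{equation}\label{E1}
\nabla X=I+E+O(t^{2\gamma}),\qquad\n{(E,F)}_{L^\infty}+\ell^\vartheta\n{(E,F)}_{C^\vartheta}\lesssim t^\gamma .
\end{equation}
We have $|X(t',x)-x|\lesssim t'^\gamma|x|$. Combining this with \eqref{v1} and \eqref{quasi},
\begin{equation}\label{E2}
|(E,F)\circ X^{-1}-(E^\sharp,F^\sharp)|\lesssim t^{\gamma+\epsilon}(1+|x|/\ell)^\vartheta .
\end{equation}

\subsubsection{The magnetic field}
We write $\cO(t^\mu)$ for a field whose $L^{p_\pm}$ norms are $O(t^\mu h^{-\sigma_\pm})$. A product of $\cO(t^\mu)$ and $\cO(t^{\mu'})$ has $|\cdot|_t\lesssim t^{\mu+\mu'}$. Bounded fields are $\cO(t^{\epsilon_0})$. Below, $(p,\sigma)$ stands for either $(p_\pm,\sigma_\pm)$.

\begin{lemma}\label{wkb}
We have $\bin\in B^{-\sigma}_{p,\infty}$. If $m(\xi)$ is $e^{-|\xi|^{2\beta}}$ or $m_{ik}(\xi)\triangleq\xi_i\xi_k|\xi|^{2\beta-2}e^{-|\xi|^{2\beta}}$, then
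\[
m(-ih\nabla)\bin=\sqrt D\,\chi_0\sum_jm(h\nabla\phi_j)a_j\cos\phi_j+\cO(t^{\epsilon_0}).
\]
\end{lemma}

\begin{proof}
Split \eqref{datum} into pieces $g_R=a_Re^{\pm i\phi_j}$ supported in $|x|\approx R$, with $R\lesssim1$ dyadic. Then $\n{g_R}_{L^p}\lesssim R^{3/p-\kappa}=R^{-q\sigma}$. Each division of an amplitude by $-|\nabla\phi_j|^2$ inverts $\Delta$ up to a relative error $R^{q-1}$. Iterating, we get
\[
g_R=\Delta g_R'+g_R'',\qquad\n{g'_R}_{L^p}\lesssim R^{q(2-\sigma)},\qquad\n{g''_R}_{L^p}\lesssim R .
\]
Use this when $R^q<2^{-j}$, and the trivial bound otherwise. This gives $\n{\Delta_j\bin}_{L^p}\lesssim2^{j\sigma}$.

Let $\nu>0$ be small. The pieces with $R\le\ell t^\nu$ contribute $O(h^{-2}(\ell t^\nu)^{q(2-\sigma)}+\ell)$ to the left side, which is $\cO(t^{\epsilon_0})$. They contribute less to the right side, by the decay of $m$.

For $R>\ell t^\nu$, Taylor's formula gives
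\[
\n{g_R(\cdot-x')-e^{\mp ix'\cdot\nabla\phi_j}g_R}_{L^p}\lesssim R^{-q\sigma}\min\{1,|x'|R^{-(1+q)/2}\}.
\]
The kernel of $m$ has a finite moment of order $\beta'=\min\{\beta,1\}$, by \eqref{kernel}. So these pieces produce an error of size $h^{-\sigma}t^{-C\nu}\ell^{\beta'(q-1)/2}$. The terms with $a'_j$ carry an additional factor $R^{q-1}$. Both errors are $\cO(t^{\epsilon_0})$ for small $\nu$.
\end{proof}

We take $J$ so large that the expansion also holds for $S_J\bin$ when $t\ge1/n$. Let $\bar b(t)\triangleq e^{-t\Lambda^{2\beta}}S_J\bin$. It is $\cO(1)$ for all $t$.

To solve \eqref{ind} we follow the heat kernel along the flow, a device that we take from Silvestre \cite{S12}. For a Fourier multiplier $M$ put
\[
\cQ_M(\bu,g)\triangleq\bu\cdot\nabla Mg-M(\bu\cdot\nabla g)+M(g\cdot\nabla\bu).
\]
Let $M_0$ be $I$ or $\Delta_j$, and $M=M_0e^{-(t-t')\Lambda^{2\beta}}$. Differentiating $(M\Xi(t'))\circ X(t')$ in $t'$ gives
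\begin{equation}\label{duh}
(M_0\Xi(t))\circ X(t)=M_0\bar b(t)+\int_0^t\big(\cQ_M(\bu,\Xi)+Mf\big)(t')\circ X(t')\,dt' .
\end{equation}
The flow preserves volume. With $M_0=\Delta_j$, Lemma \ref{comm}(1) and Gronwall's inequality show that $\Xi$ is bounded in $B^{-\sigma}_{p,\infty}$, uniformly in $n$ and $t$. Summing Lemma \ref{comm}(1) in $j$ now gives, for $M_0=I$,
\begin{equation}\label{Q1}
\n{\cQ_M(\bu,\Xi)(t')}_{L^p}\lesssim(t-t')^{-\sigma/2\beta}t'^{\gamma-1}.
\end{equation}
As $\sigma<2\beta$, it follows that $\Xi\circ X=\bar b+\cO(t^\gamma)$ for all $t$.

We need the next term of this expansion. Let $K$ be the kernel of $M=e^{-(t-t')\Lambda^{2\beta}}$ on $\R^3$. Then
\[
\cQ_M(\bu,g)(x)=\int_{\R^3}\big[\nabla K(x-x')\cdot(\bu(x)-\bu(x'))+K(x-x')\nabla\bu(x')\big]g(x')\,dx' .
\]
By \eqref{kernel}, for every $p\in[1,\infty]$,
\begin{equation}\label{Qp}
\n{\cQ_M(\bu,g)}_{L^p}\lesssim\n{\nabla\bu}_{L^\infty}\n g_{L^p}.
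\end{equation}
Let $\nu>0$ be small in terms of $\gamma$. By \eqref{Q1}, the times $t'\le t^{1+\nu}$ contribute $\cO(t^{\gamma+\nu\gamma})$ to \eqref{duh}. For the later times we replace $\Xi$ by $\bar b\circ X^{-1}$. By \eqref{Qp} this costs $\cO(t^{2\gamma-C\nu})$.

Next substitute $x=X(t',a)$ and $x'=X(t',a-a')$. We have
\begin{align*}
x-x'&=a'+O(t'^\gamma|a'|),\\
\bu(x)-\bu(x')&=G(t',a)a'+O\big(t'^{\gamma-1}|a'|\,(t'^\gamma+(|a'|/\ell(t'))^\vartheta)\big),
\end{align*}
and $\nabla\bu(x')=G(t',a)+O(t'^{\gamma-1}(|a'|/\ell(t'))^\vartheta)$. By \eqref{kernel} and Young's inequality, we may therefore replace the bracket by
\[
\nabla K(a')\cdot G(t',a)a'+K(a')G(t',a).
\]
The cost is $\cO(t^{\gamma-C\nu}(t^\gamma+(h/\ell)^\vartheta))$.

Since $G$ is trace-free, the first summand has symbol $2\beta(t-t')G_{ik}\xi_i\xi_k|\xi|^{2\beta-2}\hat K(\xi)$. Apply both summands to $\bar b(t')$, integrate in $t'$, and restore the times $t'\le t^{1+\nu}$ at the cost $\cO(t^{\gamma+\nu\gamma})$. Since $F=\int_0^t(1-t'/t)G\,dt'$, we obtain
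\[
\Xi\circ X=\bar b+E\bar b+2\beta F_{ik}\,m_{ik}(-ih\nabla)S_J\bin+\cO(t^{\gamma+\epsilon}).
\]
The contribution of $f$ is $O(t^\gamma)$ in $L^\infty$ and is included in the error. By Lemma \ref{wkb} and \eqref{eik}, for $t\ge1/n$,
\begin{equation}\label{exp}
b\circ X=\sqrt D\chi_0e^{-tx_3^{-\zeta}}\sum_j\big(I+E+2\beta tx_3^{-\zeta}\,k_j\cdot Fk_j\big)a_j\cos\phi_j+\cO(t^{\gamma+\epsilon}).
\end{equation}

\subsubsection{The Maxwell stress}
Let $\mathsf w\triangleq D\chi_0^2e^{-2tx_3^{-\zeta}}$. This function depends only on $x_3$, so $\dv(\mathsf wS)=0$. For a divergence-free test field $\varphi$,
\[
\int\mathsf wS:\nabla(\varphi\circ X)=0,\qquad\int\mathsf wP\,(\dv\varphi)\circ X=0 .
\]
Adding these and changing variables, we find that
\[
\PP\dv\big[\big(\mathsf w\Sigma+\mathsf wS(\nabla X-I)^T\big)\circ X^{-1}\big]=0 .
\]
We subtract this null stress from $b\otimes b$, and use \eqref{E1} and \eqref{exp}. The zeroth-order non-oscillating term $\mathsf w\Sigma$ cancels. Also $E\Sigma+\Sigma E^T-SE^T=E\Sigma+PE^T$. So, up to an error with $|\cdot|_t\lesssim t^{\gamma+\epsilon}$, the stress $b\otimes b$ equals
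\[
\big[\chi_0^2\cL_t(E,F)+\text{oscillating terms}\big]\circ X^{-1}.
\]
The oscillating terms have the form $g\cos\Phi$, with $\Phi=2\phi_j$ or $\Phi=\phi_j\pm\phi_l$, $j\ne l$. The coefficient $g$ is affine in $(E,F)$.

To estimate them put $\nu'=(q-1)/2$, and mollify $E$ and $F$ at scale $\ell^{1+\nu'}$. By \eqref{E1} this costs $t^\gamma\ell^{\nu'\vartheta}$. Consider a dyadic piece of $g$ in $|x|\approx R$, and let $\rho=\min\{R,\ell^{1+\nu'}\}$. Then $|g|+\rho|\nabla g|\lesssim R^{-2\kappa}e^{-ctR^{-\zeta}}$. By \eqref{eik}, $g\cos\Phi=\dv Y+Y'$, where $Y$ and $Y'$ obey this bound with the additional factors $R^q$ and $R^q/\rho$. Since $(\dv Y)\circ X^{-1}=\dv((\nabla X\,Y)\circ X^{-1})$ for each entry,
\[
\n{\Delta_j[(g\cos\Phi)\circ X^{-1}]}_{L^{r_\pm}}\lesssim R^{\pm2\delta-\zeta}e^{-ctR^{-\zeta}}\min\{1,R^q(2^j+\rho^{-1})\}.
\]
Bound the minimum by the $\delta$th power of its second entry, and sum in $R$ using $(q+2)\delta<\zeta$. The oscillating terms have $|\cdot|_t\lesssim\ell^{\nu'\delta}=t^{\epsilon_0}$.

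The gradients of the coefficients of $\chi_0^2\cL_t$ are $O((\ell+|x|)^{-2\kappa-1})$. So, using \eqref{E2}, we may replace $[\chi_0^2\cL_t(E,F)]\circ X^{-1}$ by $\chi_0^2\cL_t(E^\sharp,F^\sharp)$. With \eqref{conv} and $\theta_2=1+O(t^{1/3})$, we arrive at
\begin{equation}\label{closure}
|\Pi-\chi_0^2\cL_t(E^\sharp,F^\sharp)|_t\lesssim t^{\gamma+\epsilon}\qquad(t\ge1/n).
\end{equation}

\subsubsection{Conclusion}
Let $\chi_1\in C_c^\infty(B_3)$ equal $1$ on $B_2$. If $E,F=O(t^\gamma)$, then $\chi_0^2\cL_t(E,F)$ is $O(t^\gamma)$ in $L^1$, because $2\kappa<3$. Comparing kernels, we get in $C_0(\R^3)$
\[
\chi_1\cH_\T(\chi_0^2\cL_t(E,F))=\cH\cL_t(\chi_1E,\chi_1F)+O(t^\gamma).
\]
For $(E^*,F^*)$ the cutoffs on the right may be omitted. Therefore
\begin{equation}\label{mode}
\chi_1\int_0^t\cH_\T\Pi^*dt'=E^*+O(t^{\gamma+1}).
\end{equation}
By \eqref{HPi} and dominated convergence, we can enlarge $J$ so that
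\begin{equation}\label{J}
\int_0^{1/n}\n{\cH_\T(I-S_J)\Pi^*}_{L^\infty}dt\le n^{-2}.
\end{equation}
Put $Z\triangleq\chi_1(E^\sharp,F^\sharp)-c(E^*,F^*)$. By \eqref{mode} and \eqref{J}, $\n{Z(1/n)}_{L^\infty}\lesssim n^{-\gamma-\epsilon}$. By \eqref{closure} and \eqref{HPi}, for $t\ge1/n$ the pair $Z$ solves \eqref{lin} with a source of size $t^{\gamma+\epsilon-1}$ in the first equation. Proposition \ref{inst}(1) gives
\[
\n{Z(t)}_{L^\infty}\lesssim(nt)^{\gamma+\epsilon/2}n^{-\gamma-\epsilon}+\int_{1/n}^t(t/t')^{\gamma+\epsilon/2}t'^{\gamma+\epsilon-1}dt'\lesssim t^{\gamma+\epsilon}.
\]
Inserting this in \eqref{closure} proves \eqref{goal}.

The first estimate of the proposition is \eqref{v1}. For the second, apply \eqref{v1}, with exponent $\gamma+\epsilon$, to the part of $v-cv^*$ generated after time $1/n$. By \eqref{J}, the gradient of the earlier part is $O(n^{-2}t^{-1})$ for $t\ge2/n$.

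Finally, \eqref{v1} and \eqref{quasi} hold for $v^*$. So $\mathfrak a<\infty$ and, by \eqref{mode}, $\chi_1\int_0^t\nabla v^*dt'=E^*+O(t^{\gamma+\epsilon})$. Proposition \ref{inst}(2) now gives $\mathfrak a>0$. \qed

\section{Proof of Theorem \ref{T4}}
Write again $\alpha=m_1$ and $\beta=m_2$. We argue pathwise with \eqref{path}, where now $z\in C_tC^2_x$. Uniqueness in law then follows by the Yamada--Watanabe argument. We shall use that $H^a\cdot H^{a'}\subset L^2$ when $a,a'>0$ and $a+a'\ge\frac32$.

\subsection{Reduction to $L^2_tV$}
Suppose that $U\in L^\infty(t_1,t_2;H^a)$ with $0\le a<\frac32$, where $a>0$ if one of the inequalities in \eqref{crit} is an equality. The stress is bounded in $B^{2a-3/2}_{2,\infty}$. So, away from $t_1$, the field $v$ is bounded in $B^{2a+2\alpha-5/2}_{2,\infty}$. Hence $u$ is bounded in $H^\rho$ for $0<\rho<\min\{2a+2\alpha-\frac52,\frac52\}$. By Lemma \ref{comm}(2),
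\[
\frac d{dt}\n{\Delta_j\Xi}_{L^2}+c2^{2\beta j}\n{\Delta_j\Xi}_{L^2}\lesssim2^{j(5/2-\rho-a)} .
\]
Thus $\Xi$ is bounded in $B^{a+\rho+2\beta-5/2}_{2,\infty}$ away from $t_1$.

The field $v$ has gained $a+2\alpha-\frac52>0$ derivatives. The field $\Xi$ has gained any number less than $\min\{2a+2\alpha+2\beta-5,2\beta\}>0$. After finitely many steps $a$ is close to $\frac32$. One more step shows that, away from $t_1$, $v$ is bounded in $H^\alpha\cap W^{1,\infty}$ and $\Xi$ in $H^\beta\cap L^\infty$.

We may therefore differentiate $\theta_1(t_1)\n v_{L^2}^2+\theta_2(t_1)\n\Xi_{L^2}^2$. The terms containing $z$ are bounded by $C(1+\n v_{H^1})$. The cubic terms cancel, except for $o(1)\int\Xi\otimes\Xi:\nabla v$ as $t\to t_1$. This integral is at most $C\n\Xi_{L^2}\n\Xi_{H^\beta}\n v_{H^\alpha}$, so it is absorbed by the dissipation. It follows that $U\in L^2(t_1,t_2;V)$.

It remains to compare two solutions $U^1,U^2\in L^\infty_tH\cap L^2_tV$ with the same datum. By weak continuity it is enough to show that they agree for a short time. We write $\delta f=f^1-f^2$.

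\subsection{The case $\beta>1$}
By the product law, each of $u\cdot\nabla u'$, $b\cdot\nabla u$ and $u\cdot\nabla b$ is bounded in $L^2$ by the product of the corresponding norms in $V$. In the energy estimate for $\delta U$, the transport terms with velocity $u^1$ vanish. In the Lorentz force we move the derivative onto $\delta u$. We obtain
\[
\frac d{dt}\n{\delta U}_H^2+2\n{\delta U}_V^2\lesssim(\n{U^1}_V+\n{U^2}_V)\n{\delta U}_V\n{\delta U}_H .
\]
Gronwall's inequality gives $\delta U=0$.

\subsection{The case $\beta\le1$}
Here $\alpha\ge\frac32$. Eulerian differences lose a derivative, so we use Lagrangian coordinates, as Danchin and Mucha do in another setting \cite{DM12}. On $[0,T]$ put
\[
\n f_Z\triangleq\n{\nabla f}_{L^1_tL^\infty}+\n f_{L^{3/2}_tL^\infty},\qquad\n f_\#\triangleq\n f_{L^2_tH^\beta}+\n f_{L^3_tH^{2\beta/3}} .
\]
We have $\n{U^i}_\#=o(1)$ as $T\to0$. Let $\Gamma_\tau$ be the kernel of $e^{-\tau\Lambda^{2\alpha}}\PP\dv$. Then $|\nabla^k\Gamma_\tau|\lesssim\Gamma^k_\tau\triangleq(\tau^{1/2\alpha}+|x|)^{-4-k}$. We claim that
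\begin{equation}\label{bil}
\Big\lVert\int_0^t\Gamma^1_{t-t'}*|fg|\,dt'\Big\rVert_{L^1_tL^\infty}+\Big\lVert\int_0^t\Gamma^0_{t-t'}*|fg|\,dt'\Big\rVert_{L^{3/2}_tL^\infty}\lesssim\n f_\#\n g_\# .
\end{equation}
For dyadic $R\le1$, let $\mathfrak m_R(f)=\sup_x\n f_{L^2(B_R(x))}$. Then $\mathfrak m_R(f)\lesssim\sum_j\min\{1,(2^jR)^{3/2}\}\n{\Delta_jf}_{L^2}+R^{3/2}\n f_{L^2}$. Hence $\sum_RR^{-2\beta}\mathfrak m_R(f)^2\lesssim\n f_{H^\beta}^2$. Since $2\alpha-5\ge-2\beta$,
\[
\int_0^1\n{\Gamma^1_\tau*|fg|}_{L^\infty}d\tau\lesssim\sum_RR^{2\alpha-5}\mathfrak m_R(f)\mathfrak m_R(g)\lesssim\n f_{H^\beta}\n g_{H^\beta}.
\]
This bounds the first term. For the second,
\[
\n{\Gamma^0_\tau*|fg|}_{L^\infty}\lesssim\tau^{-(4-4\beta/3)/2\alpha}\n f_{H^{2\beta/3}}\n g_{H^{2\beta/3}},
\]
and the power of $\tau$ is integrable. This proves \eqref{bil}.

Write $u=u_L+u_N$, with $u_L\triangleq z_1+e^{-t\Lambda^{2\alpha}}v(0)$ common to both solutions. Then $\n{\nabla^ku_L}_{L^\infty}\lesssim t^{-(2k+3)/6}$ for $k\le2$. With \eqref{bil} we get $\n{u^i}_Z=o(1)$. So the flows $X^i$ of $\theta_1u^i$ preserve volume and are close to the identity in $W^{1,\infty}$. Put $\mathsf y\triangleq\n{\delta\dot X}_Z$. Then $\n{\nabla\delta X}_{L^\infty}\le\mathsf y$ and $\n{\delta X(t)}_{L^\infty}\le t^{1/3}\mathsf y$.

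The field $\mathbf b\triangleq\Xi\circ X$ solves
\[
\partial_t\mathbf b+\mathcal A_X\mathbf b=\nabla\dot X(\nabla X)^{-1}(\mathbf b+z_2\circ X)-(\nabla z_2\circ X)\dot X .
\]
If $\beta<1$, the form $\mathcal A_X$ is the Gagliardo form with kernel $c|X(a)-X(a')|^{-3-2\beta}$. If $\beta=1$, it is the Dirichlet form with coefficients $(\nabla X)^{-1}(\nabla X)^{-T}$. In both cases it is coercive on $\dot H^\beta$ and depends on $\nabla X\in L^\infty$ in a Lipschitz way. The energy estimate gives $\n{\delta\mathbf b}_{L^\infty_tL^2\cap L^2_tH^\beta}\lesssim\mathsf y$. Hence $\n{\delta(b\circ X)}_\#\lesssim\mathsf y$.

For $k=0,1$,
\[
(\nabla^ku_N)(t,X(t,a))=\int_0^t\!\!\int_{\R^3}\nabla^k\Gamma_{t-t'}\big(X(t,a)-X(t',a')\big)\,\mathbf T(t',a')\,da'dt',
\]
where $\mathbf T\triangleq(\theta_2b\otimes b-\theta_1u\otimes u)\circ X$. Let $\mathsf d=|a-a'|+(t-t')^{1/2\alpha}$, and note that $(t-t')^{1/3}\le(t-t')^{1/2\alpha}$. The argument of the kernel differs from $a-a'$ by $o(1)\mathsf d$. Its values for the two solutions differ by at most $\mathsf{yd}$. So the two kernels are $O(\Gamma^k)$ and their difference is $O(\mathsf y\Gamma^k)$.

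By \eqref{bil}, the difference of the kernels and the magnetic part of $\delta\mathbf T$ contribute $o(1)\mathsf y$ to $\n{\delta\dot X}_Z$. The kinetic part of $\delta\mathbf T$ is bounded by $C\sum_i|u^i\circ X^i||\delta\dot X|$. As $\n{u^i}_{L^3_tL^6}=o(1)$, it is $o(1)\mathsf y$ in $L^1_tL^6$. The norms of $\Gamma^1_\tau*$ and $\Gamma^0_\tau*$ from $L^6$ to $L^\infty$ are $O(\tau^{-5/6})$ and $O(\tau^{-1/2})$. So this part also contributes $o(1)\mathsf y$.

Finally, $\n{\delta((\nabla^ku_L)\circ X)}_{L^\infty}\lesssim t^{-(2k+3)/6}\mathsf y$ for $k=0,1$. We have $\dot X=\theta_1u\circ X$ and $\nabla\dot X=\theta_1((\nabla u)\circ X)\nabla X$. Collecting the terms gives $\mathsf y\le o(1)\mathsf y$. So $X^1=X^2$ for small $T$, and hence $U^1=U^2$. \qed

\section{Appendix}
\subsection{Further preliminaries}
Let $K$ be the kernel on $\R^3$ of $e^{-|\xi|^{2\beta}}$ or of $m_{ik}$. For every $\beta>0$ and $k\ge0$,
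\begin{equation}\label{kernel}
|\nabla^kK(x)|\lesssim(1+|x|)^{-3-2\beta-k}.
\end{equation}
This follows by subtracting a Gaussian from the first symbol and decomposing dyadically in $\xi$.

\begin{lemma}\label{comm}
Let $M=\Delta_je^{-\tau\Lambda^{2\beta}}$ with $\tau\ge0$, and let $\mathfrak m=e^{-c\tau2^{2\beta j}}$ with $c>0$ small. Let $u,g$ be divergence-free, with $g$ mean-zero.
\begin{enumerate}
\item If $p\ge2$ and $0<\sigma<1+\frac3p$, then
$\n{\cQ_M(u,g)}_{L^p}\lesssim\mathfrak m2^{j\sigma}\n{\nabla u}_{B^{3/p}_{p,1}}\n g_{B^{-\sigma}_{p,\infty}}$.
\item If $0<\rho<\frac52$ and $0\le a<\frac32$, then
$\n{\cQ_M(u,g)}_{L^2}\lesssim\mathfrak m2^{j(5/2-\rho-a)}\n u_{H^\rho}\n g_{H^a}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The symbol of $M$ has $k$th derivatives of size $\mathfrak m2^{-jk}$. Constants in $u$ do not contribute. Let $\tilde\Delta_k$ be an enlarged block. The part $S_{j-4}u$ contributes at most $C\mathfrak m\n{\nabla S_{j-4}u}_{L^\infty}\n{\tilde\Delta_jg}_{L^p}$, by the kernel formula for the commutator.

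For the other blocks we write the products in divergence form. A block $\Delta_ku$ with $|k-j|\le4$ contributes $C\mathfrak m2^j\n{|\Delta_ku||S_{j+8}g|}_{L^p}$, in addition to $\Delta_ku\cdot\nabla Mg$. A block with $k>j+4$ contributes
\[
C\mathfrak m2^{j(1+3/p)}\n{\Delta_ku}_{L^p}\n{\tilde\Delta_kg}_{L^p},
\]
again in addition to $\Delta_ku\cdot\nabla Mg$. The latter term is at most $C\mathfrak m2^{j(1+3/p)}\n{\Delta_ku}_{L^p}\n{\tilde\Delta_jg}_{L^p}$.

In the middle range, put $\Delta_ku$ in $L^\infty$ for (1) and $S_{j+8}g$ in $L^\infty$ for (2). The restrictions on the exponents make all the sums geometric.
\end{proof}

\begin{lemma}\label{spec}
\begin{enumerate}
\item {\rm(\cite[IV.2.11--2.12]{EN00})} Perturb the generator of a bounded strongly continuous semigroup by a compact operator. Then the new spectrum in each half-plane $\operatorname{Re}\lambda\ge\epsilon>0$ consists of finitely many eigenvalues. If the new growth bound is positive, it is their largest real part.
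\item {\rm(\cite{GS71})} Let $\mathcal T_n$ and $\mathcal T$ be holomorphic families of compact operators on a domain, with $\mathcal T_n\to\mathcal T$ in norm locally uniformly. Suppose that $I-\mathcal T$ is invertible somewhere. Then each point at which $I-\mathcal T$ is not invertible is a limit of such points for $I-\mathcal T_n$, and the latter have no other accumulation points in the domain.
\end{enumerate}
\end{lemma}

\end{document}
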